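# Primitive groups of birational transformations, and the Tits alternative in positive characteristic

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that a finitely generated group of birational transformations of an algebraic variety, of any dimension and over a field of any characteristic, is virtually solvable or contains a non-abelian free group. The main step is a theorem on groups that preserve no rational fibration.

## 1. Introduction

### 1.1. The Tits alternative

Varieties are irreducible and reduced, and $\mathrm{Bir}(X)$ denotes the group of birational transformations of $X$.

**Theorem A.–** *Let $X$ be a variety over a field $\mathbf k$ of arbitrary characteristic. Let $\Gamma$ be a finitely generated subgroup of $\mathrm{Bir}(X)$. If $\Gamma$ contains no non-abelian free group, then it contains a solvable subgroup of finite index.*

Our main concern is positive characteristic. The proof uses neither resolution of singularities nor vanishing theorems of Kodaira type.

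- The theorem applies to the Cremona groups $\mathrm{Bir}(\mathbb P^n_{\mathbf k})$ and to $\mathrm{Aut}(\mathbb A^n_{\mathbf k})$, for all $n$.

- Finite generation is necessary in characteristic $p$: the group $\mathrm{PGL}_2(\overline{\mathbf F}_p)$ is infinite, simple and locally finite.

- It follows that finitely generated amenable subgroups of $\mathrm{Bir}(X)$ are virtually solvable, and that finitely generated torsion subgroups are finite. By the Milnor–Wolf theorem, no subgroup has intermediate growth.

### 1.2. Previous results

The alternative was proved for linear groups by Tits [Ti], for $\mathrm{Aut}(\mathbb A^2_{\mathbf C})$ by Lamy [L1], and for birational transformations of complex surfaces by Cantat [Ca] and Urech [Ur]. For the plane in positive characteristic see [L2] and the survey [Lo], which records the problem in higher dimension. Lamy and Przytycki [LP] treat tame automorphisms of $\mathbb A^3$ in characteristic zero. For regular automorphisms of projective varieties, which act on a Néron–Severi group of finite rank, theorems of Tits type are due to Zhang [Zh] and, in any characteristic, to Hu [Hu].

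### 1.3. Primitive groups

Let $F$ be a perfect field, and let $K$ be the function field of a geometrically irreducible $F$-variety of dimension $n\ge1$. Let $\Gamma$ be a group of automorphisms of $K$ that map $F$ onto itself, and let $\Gamma_F$ be the subgroup fixing $F$ pointwise. We call $\Gamma$ **primitive** if it preserves no field $F\subset K'\subset K$ with $0<\mathrm{trdeg}(K'/F)<n$.

The group $\Gamma$ acts on the nef classes of the projective models of $K$ (see §2.1). Write $M\preceq M'$ if $M\cdot Z\le M'\cdot Z$ for every product $Z$ of $n-1$ nef classes. A subgroup $N$ is **slow** in $\Gamma$ if, for every finite $S\subset\Gamma$, there is a constant $C$ with the following property: for every finite $\Sigma\subset N$, some big and nef class $B$ satisfies
$$gB\preceq CB\qquad(\forall g\in S\cup\Sigma).$$
We fix a non-principal ultrafilter $\omega$ on $\mathbf N$.

**Theorem B.–** *Assume that $\Gamma$ is finitely generated and primitive, and let $N\subset\Gamma_F$ be slow in $\Gamma$. Then there are connected algebraic groups $G_\nu$ over $F$, all of the same dimension, a finite index subgroup $N'\subset N$, and a homomorphism with finite kernel from $N'$ to the ultraproduct $\prod_\omega G_\nu(F)$.*

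A typical example is given by affine maps of a simple abelian variety, with $N$ the subgroup of translations. We allow $\Gamma$ to act non-trivially on $F$ because Theorem B will be applied to generic fibers of invariant fibrations. Slow subgroups are supplied by Theorem 4.1.

**Remark 1.1.** In characteristic zero, small Seshadri constants produce fibrations [Na, HK], thanks to the differentiation lemma of [EKL]; see also [AI]. In §3.1 we replace that lemma by an estimate on osculating spaces. The use of multiplicities in §§3.2 and 3.4 follows Faltings' product theorem [Fa], and the algebraic envelope of §3.5 is in the spirit of Larsen and Pink [LaP].

## 2. Degrees and jets

We keep the notation of §1.3. Fix a normal projective model $X$ of $K$, a very ample divisor $H$ on $X$, and an algebraically closed field $\Omega$ of infinite transcendence degree over $F$. Points are $\Omega$-points. Unless another field is specified, "generic" means generic over $\overline F$.

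### 2.1. Nef classes

Let $\mathrm{Nef}(K)$ be the union, under pull-back, of the real nef cones of the projective models of $K$. The group $\Gamma$ acts on it by transport of structure and preserves intersection numbers. If $B^n>0$, then
$$M\preceq 2^{n-1}\frac{M\cdot B^{n-1}}{B^n}\,B \tag{2.1}$$
(see Lemma 4.2). We also use Siu's criterion, valid in any characteristic: $cB-M$ is big if $cB^n>nM\cdot B^{n-1}$ [Laz, Theorem 2.2.15].

A **linear system** is a finite dimensional $F$-subspace $V\subset K$ of dimension at least $2$. It defines a rational map to a projective space, hence a class $M_V\in\mathrm{Nef}(K)$. We have $M_{VW}=M_V+M_W$ and $M_{gV}=gM_V$. At a general point $x$, let

- $\rho_V(j)$ be the rank of $V_\Omega\to\mathcal O_x/\mathfrak m_x^j$;
- $\tau(V)$ be the largest vanishing order of a non-zero element of $V_\Omega$;
- $\sigma(V)$ be the largest $j$ such that $V$ generates $j$-jets.

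Then $\sigma(V)\le\tau(V)\le M_V\cdot H^{n-1}$ and $\sigma(V^a)\ge a\sigma(V)$.

### 2.2. Osculating bundles

On a dense open set, the image of $V\otimes\mathcal O$ in the bundle of $(j-1)$-jets is a subbundle of rank $\rho_V(j)$. After resolving the associated map to a Grassmannian, it extends to a vector bundle $\mathcal Q_V^j$ generated by $V$ on some model. Thus $\det\mathcal Q^j_V\in\mathrm{Nef}(K)$, and $g\det\mathcal Q^j_V=\det\mathcal Q^j_{gV}$. Taking Hasse derivatives gives, on this open set:

(2.2) *If $\varphi\in V_\Omega$ vanishes to order $\ge j+b$ at $x$, its image in $\mathcal Q^j_V$ vanishes to order $\geq b$ at $x$.*

**Lemma 2.1.** *There is a constant $\kappa$, depending only on $(X,H)$, such that*
$$\det\mathcal Q_V^j\cdot H^{n-1}\le\rho_V(j)\,(M_V\cdot H^{n-1}+\kappa j).$$

*Proof.* Fix an injection $\Omega^1_X\to\mathcal O(aH)^n$ on the smooth locus. Outside a subset of codimension $2$, the variety $X$ is smooth, $V$ generates a line bundle $M$, and $\mathcal Q^j_V$ is a subsheaf of the bundle of $(j-1)$-jets of $M$. That bundle is filtered by the sheaves $\mathrm{Sym}^i\Omega_X^1\otimes M$ for $i<j$, and they embed in direct sums of copies of $M(iaH)$. Restrict to a general complete intersection curve and take $\kappa=aH^n$. ∎

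### 2.3. Heights

Let $\Gamma$ and $N$ be as in Theorem B. Fix a finite symmetric generating set $S\ni1$ of $\Gamma$, and let $C_0\geq 1$ be the constant attached to $S$ by slowness. Write $N$ as an increasing union of finite sets $\Sigma_\nu$. For $M\in\mathrm{Nef}(K)$, set
$$h_\nu(M)=\sup\{C_0^{-m}\,gM\cdot H^{n-1}\;;\;m\ge0,\ g\in(S\cup\Sigma_\nu)^m\}.$$
This is finite by slowness and (2.1).

From now on we omit the index $\nu$. The notation $a\lesssim b$ means $a\le Cb$ with $C$ **independent of $\nu$**.

The function $h$ is homogeneous and subadditive, and $h(gM)\le C_0h(M)$ for $g\in S\cup\Sigma$. With $h(V)=h(M_V)$, Lemma 2.1 gives
$$h(\det\mathcal Q^j_V)\le\rho_V(j)\,(h(V)+\kappa j).\tag{2.3}$$
Define
$$\varepsilon=\sup_V\frac{\sigma(V)}{h(V)},\qquad T=\sup_V\frac{\tau(V)}{h(V)},$$
so that $0<\varepsilon\le T\le1$. Every rational nef class satisfies
$$M^n\le(T\,h(M))^n.\tag{2.4}$$
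Indeed, if $M$ is ample on some model, apply the inequality $\dim V\le\binom{\tau(V)+n}{n}$ to the complete linear systems of large multiples of $M$. The nef case follows by adding a small ample class.

## 3. Primitive groups of automorphisms

This section contains the proof of Theorem B. It uses three elementary lemmas, which are proved in the Appendix.

### 3.1. Invariant fibrations and Seshadri constants

**Proposition 3.1.** *We have $T\lesssim\varepsilon$.*

*Proof.* Fix $\eta>0$ with $2^{n+1}\eta<2^{-n-1}9^{-n}$.

*Step 1: a pseudo-distance.* Choose $V_1$ with $\tau(V_1)\ge Th(V_1)/2$. For a large integer $a$, set
$$V=V_1^{2a},\qquad v=\dim V,\qquad t=Th(V).$$
Then $\rho_V(j)=v$ for $j>t$. If $\varphi$ realizes $\tau(V_1)$ at a general point, the elements of $\varphi^aV_1^a$ vanish there to order $\ge t/4$. Since $\dim V_1^a\ge2^{-n-1}v$ for large $a$, we get
$$\rho_V(j)\le(1-2^{-n-1})v\qquad(j\le t/4).$$
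By the pigeonhole principle, there are integers $t/8\le j<j+b\le t/4$ with
$$b\ge\eta t/20,\qquad\rho_V(j+b)-\rho_V(j)\le\eta v.$$

Let $U\subset X$ be a dense open set, defined over $F$, over which these ranks are constant. We shall shrink it finitely many times. For $x\in U$, let $W_x$ be the kernel of $V_\Omega\to\mathcal O_x/\mathfrak m_x^j$, and set
$$d_V(x,y)=\dim W_x/(W_x\cap W_y).$$
This is a pseudo-distance with Zariski closed sublevel sets. Since $9j>t$, Lemma 6.2(1) shows that the spaces $W_x$ at $9^n$ general points have zero intersection. Hence
$$d_V(x,y)\ge2^{-n-1}9^{-n}v\quad\text{for general }(x,y).\tag{3.1}$$

Let $D$ be an irreducible curve through $x\in U$. Apply Lemma 6.1 and (2.2) to the map $W_x\to\mathcal Q^j_V$. The set $\{y\,;\,d_V(x,y)<2\eta v\}$ is defined by sections of $\det\mathcal Q^j_V$ that vanish to order $\ge\eta vb$ at $x$. Therefore
$$\det\mathcal Q^j_V\cdot D<\eta vb\,\mathrm{mult}_xD\ \Longrightarrow\ d_V(x,y)\le2\eta v\quad(\forall y\in D\cap U).\tag{3.2}$$
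The same statements hold for each $gV$, with the same $j$ and $b$.

*Step 2: short curves.* Set $P=\sum_{g\in S^n}\det\mathcal Q^j_{gV}$. Since $j\le h(V)$, inequality (2.3) gives $h(P)\le C_1v\,h(V)$, with $C_1$ independent of $\nu$ and $V$. On a model carrying all the summands, add a small rational ample class to $P$. We get an ample class $P'$ with $h(P')\le2C_1v\,h(V)$.

The Seshadri constant of an ample class at a smooth point is at most the asymptotic order of jets generated by its multiples. This follows from Serre vanishing on the blow-up; see [Laz, Theorem 5.1.17]. So the Seshadri constant of $P'$ at any $x\in U$ is at most $\varepsilon h(P')$, and there is a curve $D\ni x$ with
$$P\cdot D\le3C_1\varepsilon v\,h(V)\,\mathrm{mult}_xD.$$
Suppose that $\varepsilon<\eta^2T/(60C_1)$. Then (3.2) applies to $D$ and to all the systems $gV$, $g\in S^n$. We show that this contradicts primitivity.

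*Step 3: the fibration.* For $0\le l\le n$, set
$$Z_l=\{(x,y)\in U^2\;;\;d_{gV}(x,y)\le2^{l+1}\eta v\ \text{ for all }g\in S^{n-l}\}.$$
Let $n+e_l$ be the largest dimension of a component of $Z_l$ that contains the diagonal. Step 2 and (3.1) give $1\le e_0\le\dots\le e_n\le n-1$. So $e_l=e_{l+1}=:e$ for some $l<n$.

Define $Y$ by the inequalities $d_{gV}\le2^{l+1}\eta v$ for $g\in S^{n-l-1}$. Then $Z_l\subset Y$ and $Y\circ Y\subset Z_{l+1}$. By Lemma 6.3, $Y$ has a unique component $E$ of dimension $n+e$ containing the diagonal, and $E$ is defined over $F$.

Each $s\in S$ acts on the local ring of $K\otimes_FK$ along the diagonal, and transforms the conditions on $d_{gV}$ into the same conditions on $d_{sgV}$. So it maps the germ of $Z_l$ into that of $Y$. Since $E\subset Z_l$, uniqueness gives $sE=E$. Thus the field
$$K'=\{\varphi\in K\;;\;\varphi(x)=\varphi(y)\text{ on }E\}$$
is $\Gamma$-invariant. Its transcendence degree over $F$ is positive by Lemma 6.3, and less than $n$ because $e\ge1$. This is the desired contradiction. ∎

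### 3.2. Tame subvarieties

By Proposition 3.1, for each $\nu$ we can choose an integer $t\ge\nu$ and a linear system $V$ that generates $t$-jets on a smooth dense open set $U$, with $h(V)\lesssim t/T$. These data remain fixed until the end of Section 3. Set
$$L=M_V/t,\qquad\mathcal Q^j=\mathcal Q^j_V,\qquad\rho(j)=\tbinom{j+n-1}{n}\quad(j\le t).$$

For a subvariety $Y\subset X^m$ that meets $U^m$, define
$$\deg Y=\Big(\sum_i\mathrm{pr}_i^*L\Big)^{\dim Y}\cdot Y,$$
computed on the strict transform of $Y$. The powers of $V^{\otimes m}$ generate jets on $Y\cap U^m$, so $\deg Y\ge1$. If $p$ is a coordinate projection and $Y_0$ is a general fiber of $p|_Y$, then
$$\deg Y\ge\deg\overline{p(Y)}\cdot\deg Y_0 .\tag{3.3}$$
So $\deg Y$ bounds both $\deg\overline{p(Y)}$ and the number of components of $Y_0$.

A rational nef class $M$, depending on $\nu$, is **controlled** if $h(M)\lesssim1/T$. Examples are $L$, the classes $\det\mathcal Q^j/(\rho(j)t)$, and their images under elements of $\Sigma$. If $M$ is controlled, (2.4) gives $M\cdot L^{n-1}\le(M+L)^n\lesssim1\le L^n$. By Siu's criterion, $CL-M$ is big for some $C\lesssim1$.

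A subvariety of $X^m_{\overline F}$ is **good** if it dominates each factor.

**Lemma 3.2.** *Let $\mathcal D$ be a set of effective $\mathbf Q$-Cartier divisors on a product of $m$ models of $X_{\overline F}$, with classes $\sum\mathrm{pr}_i^*M_i$ where the $M_i$ are uniformly controlled. Let $Y$ be good. Let $Z_1,Z_2,\dots$ be distinct good components of $Y\cap\bigcap_{D\in\mathcal D}\mathrm{Supp}\,D$ along which every $D\in\mathcal D$ has multiplicity $\gtrsim1$. Then $\sum\deg Z_i\lesssim\deg Y$.*

*Proof.* We may assume that the $Z_i$ have the same dimension. We show by induction on $\dim Y'$ that
$$\sum_i\mathrm{mult}_{Z_i}(Y')\deg Z_i\lesssim\deg Y'$$
for every good $Y'\subset Y$. This is clear unless $Y'$ strictly contains some $Z_i$. In that case some $D\in\mathcal D$ does not contain $Y'$. Since $Y'$ is good, the classes $\mathrm{pr}_i^*(CL-M_i)$ are effective on $Y'$. So the good components of the cycle $D\cdot Y'$ have total degree $\lesssim\deg Y'$. Moreover $\mathrm{mult}_{Z_i}(D\cdot Y')\ge\mathrm{mult}_{Z_i}(D)\,\mathrm{mult}_{Z_i}(Y')$, and every component that contains some $Z_i$ is good. Apply the induction hypothesis to these components. ∎

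Set $\theta=4^{-n-1}$, and fix $0<c<1$ with $(1+c)^{2n}\le1+\theta/4$.

**Lemma 3.3.** *If $Y,Y'\subset X^m$ are good, the good components of $Y\cap Y'$ have total degree $\lesssim\deg Y\deg Y'$.*

*Proof.* Take $j=\lfloor t/2\rfloor$ and $b=\lfloor cj\rfloor$. Consider the set of pairs $(x,y)\in U^2$ for which $V_\Omega\to\mathcal Q^j_x\oplus\mathcal Q^j_y$ is not onto. The diagonal is one of its components. Indeed, when $y$ tends to $x$ along a curve, the flat limit of the two fat points lies in the scheme defined by $\mathfrak m_x^{2j}$, and $V_\Omega$ surjects onto $\mathcal O_x/\mathfrak m_x^{2j}$.

By Lemma 6.1 and (2.2), this set is defined by sections of $\det\mathcal Q^j\boxtimes\det\mathcal Q^j$ whose order along the diagonal is at least
$$(2\rho(j)-\rho(j+b))\,b\gtrsim\rho(j)t.$$
Divide their divisors by $\rho(j)t$, pull them back by the $m$ projections $X^m\times X^m\to X\times X$, and apply Lemma 3.2 to $Y\times Y'$. ∎

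A **tame variety** in $X^m$ is a sequence $(Y_\nu)$ of good subvarieties of bounded degree. Equalities, inclusions and all other properties are understood for $\omega$-almost all $\nu$. A **tame set** is a finite union of tame varieties. When we intersect, we discard the components that are not good.

The variety $X^m$ is tame. Tame sets are stable under products, closures of coordinate projections, intersections, and the action of an element of $N$ on a coordinate. They satisfy the descending chain condition, by induction on dimension. So every family of tame varieties in $X^m$ lies in a smallest tame set, which we call its **tame closure**.

**Lemma 3.4.** *Let a tame variety $A$ be the tame closure of a family $(A_i)$. Let $W\subset A\times X^s$ be a tame set which contains, for each $i$, a tame variety dominating $A_i$ with relative dimension $\ge e$. Then some component of $W$ dominates $A$ with relative dimension $\ge e$.*

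*Proof.* Take $m>\dim A$, and let $W_m$ be the $m$-fold fiber product of $W$ over $A$. For each $i$, it contains a tame variety of dimension $\ge me$ that dominates $A_i$. Hence the projections of the components of $W_m$ of dimension $\ge me$ cover all the $A_i$, and one of these components dominates $A$. The generic fiber of $W\to A$ therefore has dimension at least $(me-\dim A)/m>e-1$. ∎

### 3.3. The tame closure of $N$

View the elements of $N$ as birational transformations of $X$. For $g\in N$, the graph $\Delta_g^r\subset X^r\times X^r$ of its diagonal action on $X^r$ is tame. Consider the tame closure of all these graphs.

The group $N$, acting on the second factor, permutes the components of this closure, and permutes the graphs transitively. By minimality, each component contains a graph that lies in no other component. So every graph lies in exactly one component. Let $E_r$ be the component that contains the diagonal. Its stabilizer
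$$N_r=\{g\in N\;;\;\Delta_g^r\subset E_r\}$$
has finite index in $N$, and $E_r$ is the tame closure of the graphs of any finite index subgroup of $N_r$.

It follows that $E_r$ is symmetric, is invariant under permutations of the $r$ indices, and is the projection of $E_{r+1}$. It is defined over $F$, because any sequence of Galois conjugates of $E_r$ is tame and contains the same graphs. By Lemma 3.4,
$$E_{r+s}\to E_r\times X^s,\qquad(x,u;y,v)\mapsto(x,y,u),\quad\text{is dominant.}\tag{3.4}$$
Set $d_r=\dim E_r-nr$, and let $E_r(x)$ denote the fiber of $E_r$ over $x\in X^r$.

**Lemma 3.5.** *For generic $x$, the fiber $E_r(x)$ is irreducible, and $E_r(x)\times E_r(x)\subset E_r$.*

*Proof.* The components of $E_r(x)$ are conjugate over $\overline F(x)$. So each of them contains all the points $gx$, $g\in N_r$. Suppose that $A_1\ne A_2$ are two components. Let $W_0$ be the component of $E_r\times_{X^r}E_r$ that contains $\{x\}\times A_1\times A_2$. The condition $(x,y,y)\in W_0$ defines a proper tame subset of $E_r$ containing all the graphs of $N_r$, a contradiction.

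So $E_r\times_{X^r}E_r$ has a unique component $W$ that dominates $X^r$. Let $W'\subset W$ be the tame closure of the varieties $\{(x,gx,g'x)\}$, for $g,g'\in N_r$. For each $g$, it contains $\{(x,gx,z)\,;\,(x,z)\in E_r\}$. Lemma 3.4 gives $\dim W'\geq\dim E_r+d_r$, so $W'=W$. The projection of $W'$ to the last two factors lies in $E_r$, which proves the second assertion. ∎

### 3.4. Bounding the dimension

**Proposition 3.6.** *The sequence $(d_r)$ is eventually constant.*

*Proof.* Let $\Lambda$ be a large integer, independent of $\nu$. Set $r=\Lambda^{n+1}$, $j=\lfloor t/(3\Lambda)\rfloor$ and $\rho=\rho(j)$. For $z=((x_i,y_i))\in(U^2)^r$, let $R_k(z)$ be the rank of
$$V_\Omega\otimes V_\Omega\longrightarrow\bigoplus_{i=1}^r\mathcal Q^k_{x_i}\otimes\mathcal Q^k_{y_i}.$$
Lemma 6.2(2), applied to fat points of order $2j$ on $U^2$, gives the following.

(3.5) *If $Z\subset U^2$ is irreducible of dimension $\ge n+1$, then $R_j=r\rho^2$ at a general point of $Z^r$.*

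*Step 1: for $g\in N$, we have $R_j\le\theta r\rho^2$ on $\Delta^r_g$.* In this step, implied constants depend neither on $\Lambda$ nor on $g$. Take $\nu$ so large that $g^{\pm1}\in\Sigma$. The bundle $\mathcal E=\mathcal Q^j\otimes g^*\mathcal Q^j$ is generated by $V\otimes V$, and $h(\det\mathcal E)\lesssim\rho^2t/T$.

Choose independent generic points $x_1,\dots,x_r$. Let $W_i\subset V_\Omega\otimes V_\Omega$ be the subspace of elements whose images in $\mathcal E$ vanish at $x_1,\dots,x_i$. Set $b=\lfloor cj\rfloor$. By (2.2), for each $l\le i$, a subspace of $W_i$ of codimension at most $\rho(j+b)^2-\rho^2\le\theta\rho^2/4$ vanishes to order $\geq b$ at $x_l$.

Suppose that $W_i\to\mathcal E_{x_{i+1}}$ has rank $\ge\theta\rho^2/2$. Lemma 6.1 gives a non-zero section of $\det\mathcal E$ of order $\ge\theta\rho^2b/4$ at each of $x_1,\dots,x_i$. By Lemma 6.2(1) and the definition of $T$,
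$$\lfloor i^{1/n}\rfloor\,\theta\rho^2b/4\le T\,h(\det\mathcal E)\lesssim\rho^2t.$$
Hence $i\lesssim\Lambda^n$. Adding the points one at a time, we get $R_j\le(C\Lambda^n+\theta r/2)\rho^2$. We now fix $\Lambda\ge2C/\theta$, and the claim follows.

*Step 2: $R_j<r\rho^2$ on $E_r$.* Set $m=2nr+1$. For $0\le l\le m$, define
$$j_l=j-l\lfloor j/(2m)\rfloor,\qquad a_l=\lceil(2+l/m)\theta r\rho^2\rceil,\qquad D_l=\{z\,;\,R_{j_l}(z)<a_l\}.$$
These closed sets increase with $l$. Since $r\rho(j_m)^2\ge4\theta r\rho^2\ge a_m$, we have $R_j<r\rho^2$ on $D_m$.

By Lemma 6.1, the set $D_{l+1}$ is defined by sections whose order along $D_l$ is at least
$$(a_{l+1}-a_l)(j_l-j_{l+1})\gtrsim\rho^2t.$$
Their class on each factor, divided by $\rho^2t$, is controlled. By Lemma 3.2, the good components common to $D_l$ and $D_{l+1}$, for $l<m$, form a tame set.

Each $\Delta^r_g$ lies in $D_0$, hence in an increasing chain of components of $D_0,\dots,D_m$. Since $m>2nr$, two consecutive terms of this chain coincide. So this tame set contains all the graphs, hence $E_r$.

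*Step 3.* Let $(z_1,\dots,z_q)$ be a generic point of $E_q\subset(X^2)^q$, with $q$ large. By invariance under permutations, the transcendence degree $n+d_{i+1}-d_i$ of $z_{i+1}$ over $(z_1,\dots,z_i)$ is non-increasing in $i$. So it equals a constant $e$ for $i\ge i_0$, and $e\geq n$ by (3.4).

Over the algebraic closure of $F(z_1,\dots,z_{i_0})$, the remaining $z_i$ are then independent generic points of $e$-dimensional components of one fiber of $E_{i_0+1}\to E_{i_0}$. By (3.3), the number of these components is bounded independently of $\nu$. So, for $q$ large, $r$ of the points $z_i$ are generic in the same component. They form a point of $E_r$. If $e>n$, this contradicts (3.5) and Step 2. Hence $e=n$. ∎

### 3.5. The algebraic groups, and conclusion

Choose $r$ such that $d_m=d$ for all $m\ge r$. We work with an index $\nu$ for which the finitely many properties used below hold.

For generic tuples $x,y\in X^m$, write $x\sim y$ if $(x,y)\in E_m$. By Lemma 3.5, this means $E_m(x)=E_m(y)$, so $\sim$ is an equivalence relation. Let $\pi(x)$ be the Chow point of the reduced variety $E_m(x)$. Its coordinates lie in the perfect closure of $F(x)$. The point $x$ is generic in $E_m(x)$ over $\pi(x)$, because this holds for a generic point of that fiber and all generic tuples are conjugate.

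#### 3.5.1. Extending tuples

Let $x\sim y$ have length $m\ge r$, and let $u\in X^s$ be generic over $(x,y)$. By (3.4), the projection $E_{m+s}(x,u)\to E_m(x)$ is dominant and generically finite.

Thus $\pi(x)$ is algebraic over $\pi(x,u)$, and $\pi(x,u)$ has transcendence degree $ns$ over $\pi(x)$. It still has transcendence degree $ns$ over $(x,y)$, because $u$ is algebraic over $(x,\pi(x,u))$. So $y$ remains generic in $E_m(x)$ over $\pi(x,u)$.

Consequently there are generic tuples $(y,v)\sim(x,u)$, and their number is the separable degree of the map (3.4). For $s=1$, call this number $\delta_m$. It is bounded by (3.3), so we may assume that it does not depend on $\nu$.

#### 3.5.2. A finite quotient

The set $[u]_x=\{u'\,;\,(x,u')\sim(x,u)\}$ has $\delta_m$ elements, and it can only decrease when $x$ is lengthened. Increase $r$ so that $\delta_m=\delta$ for all $m\ge r$. For independent generic $x,x'\in X^r$ and $u\in X$, we get
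$$[u]_x=[u]_{(x,x')}=[u]_{x'}.$$
So $[u]:=[u]_x$ does not depend on $x$, and is defined over the perfect closure of $F(u)$. These finite sets are the classes of an equivalence relation on the generic points of $X$. Viewed in a symmetric power of $X$, they are the generic points of a variety $X_0$ over $F$. Changing one coordinate at a time, we see that the relation $\sim$ on $(r+1)$-tuples depends only on their images in $X_0^{r+1}$.

#### 3.5.3. Proof of Theorem B

Consider constructible bijections between dense open subsets of $X_0$, up to equality on a dense open set. Let $G$ be the group of those $\gamma$ such that $\gamma z\sim z$ whenever $z\in X_0^{r+1}$ is generic over a field of definition of $\gamma$.

If $x\sim y$ in $X^r$, the equation $\pi(x,u)=\pi(y,v)$ defines such a bijection $\gamma_{x,y}\colon[u]\mapsto[v]$. It belongs to $G$, by §3.5.1 with $s=r+1$. Conversely, let $\gamma\in G$, let $x\in X^r$ be generic over $\gamma$, and let $y$ lift $\gamma[x]$. Then $\gamma=\gamma_{x,y}$.

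So all elements of $G$ belong to a single constructible family. Membership in $G$, equality and composition are constructible conditions on the parameters, defined over $F$. We use the Weil–Hrushovski theorem: a group interpretable in an algebraically closed field, with parameters in a perfect subfield $F$, is $F$-definably isomorphic to an algebraic group over $F$ (see [vdD, Pi]).

An element $\gamma$ is determined by $x$ and $\gamma[x]$, and $\gamma[x]$ lies in the image of $E_r(x)$. So $\dim G\le d$. Now let $(x,x';y,y')$ be generic in $E_{2r}$. By (3.4), $x$ is generic over $\gamma_{x',y'}$, and $\gamma_{x',y'}[x]=[y]$ is generic in the image of $E_r(x)$. Hence $\dim G=d$. Since $E_r(x)$ is irreducible, $G$ has only one component of dimension $d$, so it is connected. This is the group $G_\nu$.

Finally, let $g\in N':=N_{r+1}$. For $\omega$-almost all $\nu$, we have $gz\sim z$ for generic $z\in X^{r+1}$. Therefore $g[u]=[gu]$, and $g$ induces an element of $G_\nu(F)$. This defines a homomorphism $N'\to\prod_\omega G_\nu(F)$. An element of its kernel maps a generic point $u$ into $[u]$, so the kernel has at most $\delta$ elements. ∎

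## 4. Actions on Lorentzian cones

A **Lorentzian cone** of rank $r\geq1$ is a convex cone $\mathcal C$ with a non-zero symmetric $r$-linear form $x_1\cdots x_r$ on its span, subject to two conditions (compare [BH]):

- the form is non-negative on $\mathcal C^r$;
- if $r\geq 2$ and $Z$ is a product of $r-2$ elements of $\mathcal C$, the bilinear form $(x,y)\mapsto xyZ$ is not positive definite on any plane.

The cone $\mathrm{Nef}(K)$ is Lorentzian by the Hodge index theorem. An element $b\in\mathcal C$ is big if $b^r>0$. The relation $\preceq$ and slow subgroups are defined as in §1.3.

**Theorem 4.1.** *Let $\Gamma$ be a finitely generated group with no non-abelian free subgroup. Assume that it acts linearly on a Lorentzian cone and multiplies the form by a character. Then $\Gamma$ has a finite index subgroup $\Gamma'$ such that $[\Gamma',\Gamma']$ is slow in $\Gamma'$.*

The proof adapts Furstenberg's argument on stationary measures [Fu] and the contracting elements of Breuillard and Gelander [BG]. Ping-pong is replaced by a recursive inequality of the kind introduced by Xie [Xi].

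### 4.1. Faces

Fix $w\in\mathcal C$ with $w^r=1$, and set $|x|=xw^{r-1}$. The **rank** $\mathrm{rk}\,x$ is the largest $i$ such that $x^iZ\ne0$ for some product $Z$ of $r-i$ elements of $\mathcal C$. The first assertion below is a case of [HX, Theorem A]. It shows that one can take $Z=w^{r-i}$.

**Lemma 4.2.** (1) *If $b$ is big, then $x\preceq2^{r-1}(xb^{r-1}/b^r)\,b$.*

(2) *If $x\preceq Cy$ and $\mathrm{rk}\,x=\mathrm{rk}\,y$, then $y\preceq C'x$ for some $C'$.*

*Proof.* Let $q$ be one of the bilinear forms above, with $q(b,b)>0$. It is negative semi-definite on $b^\perp$, so the Cauchy–Schwarz inequality gives $q(b,b)q(x,z)\le2q(b,x)q(b,z)$ for $x,z\in\mathcal C$. Hence the ratio
$$\frac{x\,z_2\cdots z_k\,b^{r-k}}{b\,z_2\cdots z_k\,b^{r-k}}$$
is at most doubled when $k$ increases by one. To make the denominators positive, add a small multiple of $b$ to each $z_k$. This proves (1).

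For (2), set $i=\mathrm{rk}\,x$ and $b=x+\delta w$. Then $b^r\ge c\,\delta^{r-i}$ with $c>0$, and $yb^{r-1}=O(\delta^{r-i})$. Apply (1) and let $\delta$ tend to $0$. ∎

Let $\widehat{\mathcal C}$ be the cone of sequences $(x_k)$ in $\mathcal C$ with $|x_k|$ bounded, endowed with the $\omega$-limit of the form. It is Lorentzian of rank $r$, and $\Gamma$ acts on it.

A **face** is a convex subcone $\mathcal F\subset\widehat{\mathcal C}$ such that $y\preceq x\in\mathcal F$ implies $y\in\mathcal F$. Its rank is the largest rank of its elements. If $x\in\mathcal F$ has that rank, Lemma 4.2(2) shows that $\mathcal F=\{y\,;\,y\preceq Cx\text{ for some }C\}$. So a strictly smaller face has strictly smaller rank.

We prove Theorem 4.1 by induction on $r$. Twisting the action by a character does not affect the conclusion, so we assume that the form is invariant. Set $\|g\|=|gw|$. If this function is bounded on $\Gamma$, as it is when $r=1$, the theorem follows from Lemma 4.2(1). We assume from now on that it is unbounded.

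### 4.2. An invariant face

Suppose that a finite index subgroup, which we rename $\Gamma$, preserves a face $\mathcal F$ of rank $0<i<r$. Let $x\in\mathcal F$ have rank $i$. We claim that
$$(y_1\cdots y_i\,z_{i+1}\cdots z_r)\,(x^iw^{r-i})=(y_1\cdots y_i\,w^{r-i})\,(x^iz_{i+1}\cdots z_r)\tag{4.1}$$
for all $y_a\in\mathcal F$ and $z_a\in\widehat{\mathcal C}$.

After adding small multiples of $x$ to the $y_a$ and of $w$ to the $z_a$, all these products are positive. Fix $i-1$ factors in $\mathcal F$ and $r-i-1$ other factors. The remaining bilinear form vanishes on $\mathcal F\times\mathcal F$. By the signature condition, $\mathcal F$ spans at most a line modulo its kernel. Hence the factor by which a product changes when one $y_a$ is replaced by $x$ does not depend on $z_{i+1},\dots,z_r$. This proves (4.1).

So $\Gamma$ acts on two Lorentzian cones of smaller rank: the cone $\mathcal F$ with the form $y_1\cdots y_iw^{r-i}$, and the cone $\widehat{\mathcal C}$ with the form $x^iz_{i+1}\cdots z_r$. By (4.1), it multiplies each form by a character. By induction, one finite index subgroup $\Gamma'$ satisfies the conclusion for both cones.

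Given $S\subset\Gamma'$, let $C$ be a constant that works for both. Given $\Sigma\subset[\Gamma',\Gamma']$, let $y\in\mathcal F$ and $z\in\widehat{\mathcal C}$ be the corresponding big elements, and set $b=y+\delta z$. Up to $O(\delta^{r-i+1})$, we have
$$b^r=\delta^{r-i}\tbinom ri\,y^iz^{r-i},$$
$$gb\cdot b^{r-1}=\delta^{r-i}\Big(\tbinom{r-1}{i-1}\,gy\cdot y^{i-1}z^{r-i}+\tbinom{r-1}{i}\,y^i\cdot gz\cdot z^{r-i-1}\Big).$$
By (4.1), for small $\delta$ we get $b^r>0$ and $gb\cdot b^{r-1}<2Cb^r$ for all $g\in S\cup\Sigma$. The same inequalities hold for some term $b_k\in\mathcal C$ of the sequence $b$. Lemma 4.2(1) gives $gb_k\preceq2^rCb_k$, which proves the theorem in this case.

### 4.3. No invariant face

Suppose now that no face of rank $0<i<r$ has a finite orbit. We construct a free subgroup, which contradicts the hypothesis.

**Lemma 4.3.** *Given finitely many $x_a\in\widehat{\mathcal C}$ with $|x_a|>0$ and finitely many proper faces $\mathcal F_b$, there is $\gamma\in\Gamma$ such that $\gamma x_a\notin\mathcal F_b$ and $\gamma^{-1}x_a\notin\mathcal F_b$ for all $a,b$.*

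*Proof.* Let $\mu$ be the uniform measure on a finite symmetric generating set. The $\omega$-limit $m$ of the averages $\frac1k\sum_{l=1}^k\mu^{*l}$ is a symmetric, finitely additive probability measure with $\mu*m=m$. Set $\phi(\mathcal F)=m\{\gamma\,;\,\gamma x_a\in\mathcal F\}$, and let $i\ge1$ be the smallest rank of a face with $\phi>0$.

Distinct faces of rank $i$ meet in a face of smaller rank, so the sum of $\phi$ over all faces of rank $i$ is at most $1$. Hence $\phi$ attains its maximum among them on a finite set. This set is $\Gamma$-invariant, because $\phi(\mathcal F)=\sum_s\mu(s)\phi(s^{-1}\mathcal F)$. So $i=r$, and the set of $\gamma$ to be avoided has measure zero. ∎

A sequence $g=(g_k)$ in $\Gamma$ defines a map
$$\hat g\colon\widehat{\mathcal C}\to\widehat{\mathcal C},\qquad(x_k)\mapsto(g_kx_k/\|g_k\|).$$
If $y\preceq x$ and $\delta>0$, Lemma 4.2(1) gives
$$y_k\preceq2^r(x_k+\delta w)\quad\text{for }\omega\text{-almost all }k.\tag{4.2}$$
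Hence $\hat gy\preceq2^r\hat gx$, and $\{x\,;\,|\hat gx|=0\}$ is a face. It is proper because $|\hat gw|=1$.

Define $\mathrm{rk}\,g=\mathrm{rk}(\hat gw)$. It is less than $r$ if and only if $\lim_\omega\|g_k\|=\infty$. Call a pair $(g,g')$ *transverse* if $|\hat g\hat g'w|>0$. In that case $\hat g\hat g'$ and $\widehat{gg'}$ are proportional, up to numerical equivalence, so $\mathrm{rk}(gg')\le\mathrm{rk}\,g$.

Let $g$ have the smallest possible rank $i$; thus $1\le i<r$. We apply Lemma 4.3 three times.

1. Choose $\gamma$ such that $(g,\gamma^{\pm1}g^{-1})$ are transverse. Then $f=g\gamma g^{-1}$ and $f^{-1}$ have rank $i$.
2. Choose $\gamma'$ such that, for $p=\gamma'f$, the pairs $(p,p)$ and $(p^{-1},p^{-1})$ are transverse.
3. Choose $\gamma''$ such that, for $q=\gamma''p\gamma''^{-1}$, all eight pairs $(p^{\pm1},q^{\pm1})$ and $(q^{\pm1},p^{\pm1})$ are transverse.

Let $a,a'\in\{p^{\pm1},q^{\pm1}\}$ be letters that do not cancel. By minimality, $\hat a\hat a'w$ and $\hat aw$ both have rank $i$. By Lemma 4.2(2) and (4.2), there is a constant $C\ge1$ such that, for every $\delta>0$ and $\omega$-almost all $k$,
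$$\frac{a_kw}{\|a_k\|}\preceq C\Big(\frac{a_ka'_kw}{\|a_k\|\,\|a'_k\|}+\delta w\Big).\tag{4.3}$$
Take $\delta=1/(4C^2)$. Fix an index $k$ for which (4.3) holds for all such pairs, and for which the four letters have norm greater than $2C$.

Let $s_1\cdots s_m$ be a non-empty reduced word in $p_k$ and $q_k$, and set
$$u_l=\frac{\|s_1\cdots s_l\|}{\|s_1\|\cdots\|s_l\|}.$$
Applying $s_1\cdots s_l$ to (4.3) gives $u_{l+1}\le C(u_{l+2}+\delta u_l)$. Since $u_0=u_1=1$, induction gives $u_{l+1}\ge u_l/(2C)$. Hence $\|s_1\cdots s_m\|>1$, and the word is not the identity. So $p_k$ and $q_k$ generate a free group. This completes the proof of Theorem 4.1. ∎

## 5. Proof of Theorem A

### 5.1. Linear groups

We use Tits' theorems [Ti, Theorems 1 and 2]. A linear group with no non-abelian free subgroup is virtually solvable in characteristic zero. In any characteristic, it has a solvable normal subgroup with locally finite quotient. Recall also that virtually solvable groups are stable under extensions.

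**Lemma 5.1.** *Let $F$ be the perfect closure of a finitely generated field, and let $G_\nu$ be connected algebraic groups of dimension $d$ over $F$. A subgroup of $\prod_\omega G_\nu(F)$ with no non-abelian free subgroup is virtually solvable.*

*Proof.* The quotient of $G_\nu$ by its solvable radical is semisimple. Its adjoint representation gives a homomorphism $G_\nu(F)\to\mathrm{GL}_d(F)$ whose kernel is solvable of derived length at most $d+1$. So it suffices to treat a subgroup $A\subset\mathrm{GL}_d(F^*)$, where $F^*$ is the ultrapower of $F$, and we may assume that the characteristic is $p>0$.

The field $F^*$ is perfect and contains only finitely many elements algebraic over $\mathbf F_p$. Pass to a finite index subgroup and divide by the radical of the Zariski closure. We may then assume that this closure is connected and semisimple.

Solvable normal subgroups of $A$ are now finite, so $A$ is a torsion group by Tits' theorem. Its elements therefore have only finitely many characteristic polynomials. By connectedness, the characteristic polynomial is constant on the closure. The closure is thus unipotent, hence trivial. ∎

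### 5.2. Conclusion

Let $\Gamma\subset\mathrm{Bir}(X)$ be finitely generated, with no non-abelian free subgroup. Choose generators of $\mathbf k(X)$ over $\mathbf k$. Adjoin to them the coefficients of formulas for the generators of $\Gamma$ and their inverses. We obtain a $\Gamma$-invariant field $\mathcal K$, finitely generated over its prime field, on which $\Gamma$ acts faithfully.

Consider chains
$$K_0\subsetneq K_1\subsetneq\dots\subsetneq K_m=\mathcal K$$
of subfields that are algebraically closed in $\mathcal K$ and invariant under a finite index subgroup of $\Gamma$. Choose one of maximal length, and replace $\Gamma$ by that subgroup. Let $\Gamma_i$ be the image of $\Gamma$ in $\mathrm{Aut}(K_i)$. The field $K_0$ is finite over the prime field, so $\Gamma_0$ is finite. We show by induction that $\Gamma_i$ is virtually solvable.

Let $F$ be the perfect closure of $K_{i-1}$, and set $K=K_iF$. Then $K/F$ is as in §1.3, and $\Gamma_i$ acts faithfully on $K$. Every finite index subgroup of $\Gamma_i$ is primitive. Indeed, if it preserved a field $K'$ of intermediate transcendence degree, the algebraic closure of $K'\cap K_i$ in $\mathcal K$ would lengthen the chain.

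Theorem 4.1, applied to $\mathrm{Nef}(K)$, gives a finite index subgroup $\Gamma'\subset\Gamma_i$ in which $N=[\Gamma',\Gamma']\cap\Gamma'_F$ is slow. By Theorem B and Lemma 5.1, the group $N$ is virtually solvable. The quotient $\Gamma'/N$ embeds in $\Gamma'/[\Gamma',\Gamma']\times\Gamma_{i-1}$, so $\Gamma_i$ is virtually solvable. For $i=m$, this is Theorem A. ∎

## 6. Appendix: minors, fat points, and equivalence relations

### 6.1. Minors

**Lemma 6.1.** *Let $\mathcal E$ be a globally generated vector bundle, and let $W\to H^0(\mathcal E)$ be a linear map. The locus where $W\to\mathcal E_y$ has rank $<a$ is defined by sections of $\det\mathcal E$ with the following property. If a subspace of $W$ of codimension $\le c$ vanishes to order $\ge b$ at a smooth point, these sections vanish there to order $\ge(a-c)b$.*

*Proof.* Take the sections $w_1\wedge\dots\wedge w_a\wedge v_{a+1}\wedge\dots\wedge v_{\mathrm{rk}\,\mathcal E}$, with $w_i\in W$ and $v_i\in H^0(\mathcal E)$. After a change of basis in the span of the $w_i$, at least $a-c$ of them lie in the given subspace. ∎

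### 6.2. Colliding fat points

**Lemma 6.2.** *Let $W$ be a finite dimensional space of regular functions on a smooth $\Omega$-variety $Y$ of dimension $m$. Let $z_1,\dots,z_{\Lambda^e}$ be general points of a subvariety $Z$ of dimension $\ge e$. Consider the map $W\to\bigoplus_i\mathcal O_{z_i}/\mathfrak m_{z_i}^j$.*

1. *If $e=m$, its rank is at least that of $W\to\mathcal O_z/\mathfrak m_z^{\Lambda j}$, for every $z\in Y$.*
2. *If $W$ generates $\Lambda(j+m)$-jets on $Y$, it is onto.*

*Proof.* At a smooth point $z$ of $Z$, choose formal coordinates on $Y$ such that $Z$ contains $\{u_{e+1}=\dots=u_m=0\}$. Take distinct scalars $c_1,\dots,c_\Lambda$, and set $q(u)=\prod_i(u-\lambda c_i)$. Consider the ideal
$$I=(q(u_1),\dots,q(u_e),u_{e+1},\dots,u_m)\subset\Omega[[\lambda,u_1,\dots,u_m]].$$
The quotient by $I^j$ is finite and free over $\Omega[[\lambda]]$. Its generic fiber consists of $\Lambda^e$ fat points of order $j$ centered on $Z$. Its special fiber is defined by $J=(u_1^\Lambda,\dots,u_e^\Lambda,u_{e+1},\dots,u_m)^j$. By semicontinuity, our rank is at least that of $W\to\mathcal O_z/J$. Finally, $J\supset\mathfrak m_z^{\Lambda(j+m)}$, and $J\subset\mathfrak m_z^{\Lambda j}$ when $e=m$. ∎

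### 6.3. Equivalence relations

The next lemma is a variant of the construction of quotients by chains of subvarieties [Ko, IV.4]. It does not require separability.

**Lemma 6.3.** *Let $U\subset X$ be open, and let $Y\subset Z$ be closed subsets of $U^2$, defined over $F$, with $Y$ symmetric and $Y\circ Y\subset Z$. Assume that, for both sets, the largest dimension of a component containing the diagonal is $n+e$. Then $Y$ has exactly one such component $E$, and it is defined over $F$. If $e<n$, some $\varphi\in K\setminus F$ satisfies $\varphi(x)=\varphi(y)$ on $E$.*

*Proof.* For a generic point $y$, let $\mathcal A(y)$ be the set of $e$-dimensional components of the fiber $Y_y$ that contain $y$. If $A,B\in\mathcal A(y)$, then $A\times B\subset Z$. The closure of $A\times B$ over $\overline F$ is irreducible and contains the diagonal, so it has dimension at most $n+e$. It contains the closures of $A\times\{y\}$ and $\{y\}\times B$, which have dimension $n+e$. So the three closures coincide. This proves that $E$ is unique, hence defined over $F$, and that $A\times B\subset E$.

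Let $a$ be a generic point of $A$ over $\overline{F(y)}$. It is generic in $X$, and $A\in\mathcal A(a)$ because $A\times A\subset E$. If $B\in\mathcal A(a)$, then $A\times B\subset E$, so $B$ is a component of $E_y$. Hence $B$ is defined over $\overline{F(y)}$. Since it contains $a$, it equals $A$.

Thus $\mathcal A(a)$ has a single element. All generic points are conjugate, so $\mathcal A(y)$ has a single element $A(y)$, and $A(a)=A(y)$. The Chow coordinates of $A(y)$ lie in the perfect closure of $F(y)$. Suitable powers of them are elements of $K$ that take the same value at $y$ and $a$, and $(y,a)$ is generic in $E$. If $e<n$, they are not all constant, because $y\in A(y)$. ∎
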